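\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\slN}{\mathfrak{sl}_N}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hmf}{\mathrm{hmf}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}

\title{An upsilon invariant from colored $\mathfrak{sl}_N$ homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N\geq 2$ and $t=2k/N$, we extract a concordance homomorphism $\Upsilon^N(t)$ from $\Lambda^k$-colored $\slN$ homology, and we extend it to colored theta-graphs. It satisfies the genus bound, the foam inequality and the twisting inequality known for the Ozsv\'ath--Stipsicz--Szab\'o invariant $\Upsilon(t)$, with the same constants. We deduce that $\Upsilon^N_K(t)=\Upsilon_K(t)$ for all torus knots and, more generally, for all algebraic knots. For other knots the invariants can differ. We use this to find a $\Z^\infty$ summand in the group of topologically slice knots whose knot Floer complex is trivial up to acyclic summands.
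\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Knot Floer homology and Khovanov--Rozansky homology each give lower bounds for the slice genus $g_4$ which are sharp on torus knots. On the Floer side, this bound is the initial slope of a much richer invariant: the function $\Upsilon_K:[0,2]\to\mathbb{R}$ of Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS17a}, each of whose values is a homomorphism on the smooth concordance group $\mathscr{C}$. Is there a counterpart of $\Upsilon$ in Khovanov--Rozansky homology?

Functions with similar formal properties have been constructed in \cite{GLW17,LL19,Bal20b}. To our knowledge, however, the values of $\Upsilon$ on torus knots have been recovered only near the endpoints, from slice-torus invariants, and at $t=1$. The latter is due to Ballinger \cite{Bal20a}, who used Rasmussen's $E(-1)$ spectral sequence \cite{Ras15} on Khovanov homology; see also Sato \cite{Sat24}.

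Ballinger--Dunkerley \cite{BD26} recently isolated two properties which determine $\Upsilon$ on torus knots: an inequality for certain foams and an inequality for full twists. Both are stated for Alishahi's extension of $\Upsilon$ to theta-graphs \cite{Ali22}. They propose, as future work, to find invariants with these properties in colored $\slN$ homology. In this paper we construct such invariants for every $N$ and every color.

A \emph{colored $\Theta$-graph} is a graph $G\subset S^3$ with two vertices, the source and the sink, and edges $e_1,\dots,e_n$ running from the first to the second. The edges carry integer colors $k_i\geq0$ with $\sum k_i=N$, and we put $t_i=2k_i/N$. In \S~\ref{sec:homology} we associate to $G$ a number $\Upsilon^N_G\in\frac1N\Z$. An oriented knot $K$ is a graph with two edges, one colored $k$ and following the orientation, the other colored $N-k$. We write $\Upsilon^N_K(2k/N)$ for its invariant.

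\begin{theorem}\label{thm:hom}
For every $t\in\frac2N\Z\cap[0,2]$, the map $K\mapsto\Upsilon^N_K(t)$ is a homomorphism $\mathscr{C}\to\frac1N\Z$, and
$$|\Upsilon^N_K(t)|\leq\min(t,2-t)\,g_4(K).$$
\end{theorem}

Four distinct edges \emph{bound a square} if the closed path $e_1\bar e_2e_3\bar e_4$ bounds a disk which is embedded away from its corners and whose interior misses $G$. The square determines a nonorientable band $b$ from the knot $e_2\cup e_4$ to the knot $e_1\cup e_3$, with normal Euler number $e(b)$. Two edges are \emph{parallel} if they cobound an embedded disk whose interior misses $G$.

\begin{theorem}\label{thm:foam}
The invariant $\Upsilon^N_G$ does not change when a $0$-colored edge is deleted, or when two parallel edges are merged and their colors added. If $e_1,\dots,e_4$ bound a square, and $G'$ is obtained from $G$ by lowering $t_2,t_4$ and raising $t_1,t_3$ by $\delta=2s/N\geq 0$, then
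$$\Big|\Upsilon^N_{G'}-\Upsilon^N_G-\frac\delta4\,e(b)\Big|\leq\frac\delta2 .$$
\end{theorem}

The foam inequalities of \cite{BD26} are by definition the consequences of these three statements, so they all hold for $\Upsilon^N$. The twisting inequality also carries over unchanged.

\begin{theorem}\label{thm:twist}
If $G'$ results from $G$ by a positive full twist along a disk having algebraic intersection number $a_i$ with $e_i$, then
$$\Upsilon^N_{G'}-\Upsilon^N_G\geq-\min_{j\in\Z}\sum_i\binom{a_i+j}{2}t_i .$$
\end{theorem}

In \S~\ref{sec:cables} we place the Batson foams of \cite{BD26} in a neighborhood of an arbitrary companion knot. This gives a cabling inequality, and with it the two bounds reach beyond torus knots.

\begin{theorem}\label{thm:alg}
Let $K$ be a torus knot or, more generally, the link of an irreducible plane curve singularity. Then for all $N\geq2$ and $0\leq k\leq N$,
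$$\Upsilon^N_K(2k/N)=\Upsilon_K(2k/N).$$
\end{theorem}

\begin{remark}
The integer $N\Upsilon^N_K(2k/N)$ is the homological degree of a distinguished nonzero class in the reduced $\Lambda^k$-colored $\slN$ homology of $K$ (Lemma~\ref{lem:survivor}). So the whole function $\Upsilon_K$ of an algebraic knot is recorded by homological degrees in Khovanov--Rozansky homology. The proof locates these classes without computing the groups which contain them.
\end{remark}

Nevertheless $\Upsilon^N$ is not a knot Floer invariant. A knot is \emph{$\nu^+$-trivial} if its complex $\mathit{CFK}^\infty$ agrees with that of the unknot up to acyclic summands \cite{Hom17}. On such knots $\tau$, $\varepsilon$, $\Upsilon$ and the other concordance invariants of $\mathit{CFK}^\infty$ vanish. Let $\mathscr{T}_0\subset\mathscr{C}$ be the subgroup of topologically slice, $\nu^+$-trivial knots.

\begin{theorem}\label{thm:indep}
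If $N\geq6$ and $k$ is prime to $N$, then $\Upsilon^N(2k/N)$ is nonzero on some $\nu^+$-trivial knot. As $N$ ranges over the sufficiently large primes, the homomorphisms $\Upsilon^N(2/N)$ are linearly independent on $\mathscr{T}_0$. In particular, $\mathscr{T}_0$ has a $\Z^\infty$ summand.
\end{theorem}

Thus the foam and twisting inequalities do not characterize $\Upsilon$. The infinite-rank summands of topologically slice knots in \cite{Hom15,OSS17a,KP18} are detected by $\mathit{CFK}^\infty$, and so meet $\mathscr{T}_0$ trivially.

The construction follows \cite{Ras15,Bal20a}. We add the two differentials of a complex of matrix factorizations. The total complex cannot see crossings, so its homology is that of the unknot, and the knot is remembered only by the homological filtration. The foam inequality comes from homotopies which slide symmetric functions along an edge. The twisting inequality comes from a bound on the homological support of the full twist. The proofs take ideas from \cite{BD26} but do not depend on its results.

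\section{$\slN$ homology of spatial graphs}\label{sec:homology}

In \S~\ref{sec:complex} we describe a strict model for Wu's colored complex \cite{Wu14}. We study the filtration on its totalization in \S~\ref{sec:filtration} and define $\Upsilon^N$ in \S~\ref{sec:def}. We fix $N\geq2$ and work over $\C$. Let $B:\Z\to\mathbb{Q}$ be the $N$-periodic function with
$$B(k)=k(N-k)/N\qquad(0\leq k\leq N).$$
It is even and subadditive.

\subsection{The complex of a web diagram}\label{sec:complex}

An \emph{alphabet} $X$ is a finite set of variables of $q$-degree $2$. The ring $\Sym(X)$ is generated by the elementary symmetric functions $\sigma_j(X)$, and setting $X=0$ means killing them. Put $W(X)=\sum_{x\in X}x^{N+1}$. If $|X|=|Y|=m$, let $\Kos(X,Y)$ be the Koszul matrix factorization of $W(Y)-W(X)$ with rows
$$\big(c_j(X,Y)\,;\ \sigma_j(Y)-\sigma_j(X)\big),\qquad 1\leq j\leq m,$$
for a fixed choice of homogeneous $c_j$. Its differential has $q$-degree $N+1$.

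A \emph{web diagram} is a diagram of an oriented, colored graph in a square, possibly with endpoints on the boundary. At each vertex the incoming edges are consecutive and have the same total color as the outgoing ones. Edges colored $0$ are erased. A \emph{web} is a diagram without crossings.

Cut a diagram at marked points into arcs, vertices and crossings, and give a mark of color $k$ an alphabet of size $k$. An arc or vertex is assigned $\Kos(X,Y)$, where $X$ and $Y$ are the unions of its incoming and outgoing alphabets. Pieces are glued by tensor product over their common marks. We write $\hmf$ for the homotopy category of graded factorizations over the ring of the boundary alphabets. Overall shifts of $q$-degree and parity are suppressed, but homological shifts never are. We use the following results of \cite{Wu14}.

\begin{enumerate}
\item[(W1)] In $\hmf$, the factorization of a web is independent of the marks and is unchanged when a vertex is expanded into a tree of trivalent vertices. It is zero if some color exceeds $N$.
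\item[(W2)] It is unchanged when we insert into a $k$-colored edge a digon with sides colored $N$ and $N-k$, the second oriented backwards.
\item[(W3)] An oriented saddle between arcs of the same color induces a morphism. The morphism merging a circle into an arc has a right inverse in $\hmf$, and the one splitting off a circle has a left inverse.
\end{enumerate}

Consider a crossing with colors $a,b\leq N$, and put $c=\min(a,b)$. For $0\leq j\leq c$, let $L_j$ be the singular Soergel bimodule of the square ladder web whose middle uprights are colored $a+b-j$ and $j$. It is free of finite rank over the ring of the two inputs, and symmetric functions of the union of the inputs act on it as those of the union of the outputs. The \emph{Rickard complexes} are
$$R^+=(L_0\to L_1\to\dots\to L_c),\qquad R^-=(L_c\to\dots\to L_1\to L_0),$$
with $L_0$ in homological degree $0$. Their differentials have $q$-degree $1$ as maps of ladders, and the terms are shifted to make this degree $0$. The following hold for complexes of bimodules.

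\begin{enumerate}
\item[(R1)] The complexes $R^\pm$ are mutually inverse up to homotopy. Following $R^\pm$ by the vertex which merges its outputs gives, up to homotopy, that vertex alone in degree $0$ \cite[\S~2]{HRW21a}.
\item[(R2)] If $X,X'$ are the two ends of one strand, then $\sigma_j(X)-\sigma_j(X')$ acts null-homotopically on $R^\pm$ \cite{RW16,HRW21b}.
\end{enumerate}

To a crossing of sign $\pm$ we assign the tensor product of $R^\pm$ with two arcs attached to its outputs, \emph{with homological degree shifted by $\mp ab/N$}. Gluing gives, for each diagram $D$, a bounded complex $C(D)$ of matrix factorizations. Its differential $d_1$ squares to zero exactly, not merely up to homotopy. We can therefore form the factorization $\Tot C(D)$ with differential $d=d_0+d_1$, where $d_0$ is the internal differential and the usual signs are inserted.

\begin{lemma}\label{lem:crossing}
Let $D$ be a single crossing.
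\begin{enumerate}
\item[(a)] As a complex over $\hmf$, $C(D)$ is isomorphic to Wu's unnormalized complex, shifted by $\mp ab/N$.
\item[(b)] $\Tot C(D)$ is homotopy equivalent to the tensor product of two arcs, one joining the ends of each strand.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is well known (compare \cite{Bec11,Wed19}), and we recall the reason. The right-hand entries of the Koszul factorization of a ladder form a regular sequence with quotient $L_j$. After attaching arcs, the quotient map is a homotopy equivalence, so the terms of the two complexes agree. In the same way, attaching arcs respects composition of bimodules. By (R1), $C(D)$ is then invertible, so its degree zero endomorphisms up to homotopy form a one-dimensional space.

By \cite[\S~11]{Wu14}, morphisms in either direction between consecutive nonzero ladders have $q$-degree at least $1$. Those of degree $1$ form a line, spanned by Wu's differential. Hence there are no nonzero homotopies between degree zero endomorphisms of $C(D)$. If a differential between nonzero terms vanished, there would be two independent such endomorphisms. So our differentials are nonzero multiples of Wu's.

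(b) Merging the outputs only restricts the output action. By (R1), the homology of $R^\pm$ is therefore concentrated in degree $0$ and free of rank one over the inputs. By (R2) it is the bimodule $\Pi$ which identifies the two ends of each strand. So we have quasi-isomorphisms $\Pi\to R^+$ and $R^-\to\Pi$. Attaching arcs to the cone of either gives a bounded exact sequence of factorizations which are free over the boundary ring. The totalization of such a sequence is contractible.
\end{proof}

By part (a), Wu's invariance theorems apply to $C(D)$. Together with (R1) and (W1), they describe how its homotopy type as a complex over $\hmf$ depends on $D$.

\begin{enumerate}
\item[(M1)] It is unchanged by the second and third Reidemeister moves and by sliding a strand over or under a vertex.
\item[(M2)] A curl of sign $\pm$ on a $k$-colored edge shifts it by $\pm(k-k^2/N)=\pm B(k)$.
\item[(M3)] A half twist of sign $\pm$ between adjacent incoming edges of a vertex, colored $a$ and $b$, shifts it by $\mp ab/N$.
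\item[(M4)] A crossing which involves an $N$-colored strand is a single web in degree $0$, the same for both signs.
\end{enumerate}

\subsection{Filtration levels}\label{sec:filtration}

Let $\hC(D)$ be $\Tot C(D)$ with all boundary alphabets set to zero. This is a chain complex, and we denote its homology by $H(D)$. It is filtered by the subcomplexes $F^h$ of terms of homological degree at least $h$. It is also graded by the \emph{total degree} $q+(N+1)h$, in which $d$ has degree $N+1$. Removing a mark is a quasi-isomorphism on each term, so the filtered space $H(D)$ does not depend on the marks.

\begin{definition}
The diagram $D$ \emph{has level} $\ell=\ell(D)$ if $H(D)\neq0$, every class is represented in $F^\ell$, and no nonzero class is represented in $F^h$ with $h>\ell$.
\end{definition}

The equivalences (M1)--(M4) commute with $d_1$ only up to homotopy, so they do not directly act on $\hC(D)$. The next lemma gets around this. For a bounded complex $P$ over $\hmf$, write $P\geq a$ if the identity of $P$ is homotopic to a chain map vanishing in degrees less than $a$. Define $P\leq a$ similarly. Both conditions are preserved by homotopy equivalence and by gluing on a web.

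To make a crossing \emph{virtual} is to replace it by the two arcs of Lemma~\ref{lem:crossing}(b), in homological degree $0$.

\begin{lemma}\label{lem:support}
Let $E$ be a subdiagram of $D$, and let $D_0$ be obtained by making the crossings of $E$ virtual.
\begin{enumerate}
\item[(a)] If $C(E)\geq a$, and $D$ and $D_0$ have levels, then $\ell(D)\geq\ell(D_0)+a$.
\item[(b)] If $C(E)\geq a$ and $C(E)\leq a$, then $D$ has a level if and only if $D_0$ does, and in that case $\ell(D)=\ell(D_0)+a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P=C(E)$, and let $Q$ be the factorization of $E$ with virtual crossings. Lemma~\ref{lem:crossing}(b) gives a homotopy equivalence $f:Q\to\Tot P$. Suppose that $P\geq a$ and that $f$ has image in $F^h$ with $h<a$. The component $f_h:Q\to P^h$ is a cycle in the complex $\Hom_{\hmf}(Q,P^\bullet)$, which is exact in degree $h$. So $f_h=d_1\chi+[d_0,\chi']$ for some morphism $\chi:Q\to P^{h-1}$ and some map $\chi':Q\to P^h$. The homotopic map $f-[d,\chi+\chi']$ has image in $F^{h+1}$.

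After finitely many steps, $f$ has image in $F^a$. Tensoring with the rest of the diagram gives an isomorphism $H(D_0)\to H(D)$ which raises the filtration by at least $a$. This proves (a). If $P\leq a$, the dual argument gives an equivalence $\Tot P\to Q$ vanishing on the terms of degree greater than $a$. It induces an isomorphism $H(D)\to H(D_0)$ which lowers the filtration by at most $a$. The two isomorphisms together give (b).
\end{proof}

\begin{proposition}\label{prop:moves}
The moves in \textup{(M1)--(M3)}, and changes of crossings as in \textup{(M4)}, preserve the existence of a level. They change the level by the stated shifts.
\end{proposition}

\begin{proof}
The factorization $Q$ above depends only on the abstract graph underlying $E$. So Lemma~\ref{lem:support}(b) handles every move both of whose sides are equivalent to complexes concentrated in one degree. This leaves the third Reidemeister move and the vertex slide. Each is a composite of second Reidemeister moves and one replacement of a subdiagram by a web. Namely, we cancel six crossings which form a trivial braid, or we retract a strand which passes over the incoming edges of a vertex and returns over the outgoing ones (or under both). These subdiagrams are concentrated in degree $0$ by (M1).
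\end{proof}

\subsection{The invariant $\Upsilon^N$}\label{sec:def}

\begin{lemma}\label{lem:split}
Suppose $D$ has exactly one outgoing endpoint, with alphabet $Z$. When the incoming alphabets are set to zero, there is an isomorphism
$$C(D)\cong\overline C(D)\otimes_\C\Kos(0,Z)$$
of complexes of factorizations over $\Sym(Z)$, where $\overline C(D)$ is a complex of factorizations of $0$ over $\C$.
\end{lemma}

\begin{proof}
We take the last piece of $D$ to be an arc from $Z'$ to $Z$. Let $S$ be the tensor product of the rings of all marks other than $Z$, including the outputs of the Rickard complexes. Impose on $S$ the vanishing of the incoming alphabets, and the relations $\sigma_j(\text{outputs})=\sigma_j(\text{inputs})$ for each Rickard complex. Then $C(D)$ is the tensor product over $S$ of a complex of $S$-modules with one Koszul factorization of $W(Z)$. The rows of the latter are $(c_j;\sigma_j(Z)-\sigma_j(Z'))$, from the last arc, and certain $(a_r;b_r)$ with entries in $S$.

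Associate to each alphabet the series $\sum_j\sigma_j(X)\zeta^j$. For each piece other than the last arc, divide the product of the outgoing series by the product of the incoming ones. Every such ratio is $1$ modulo the ideal $(b_r)\subset S$, and their product telescopes to the series of $Z'$. Hence $\sigma_j(Z')\in(b_r)$ for $j\geq1$.

A Koszul factorization changes by an isomorphism if two rows $(a;b),(a';b')$ are replaced by
$$(a+\lambda a';b),\ (a';b'-\lambda b)\qquad\text{or by}\qquad(a+\lambda b';b),\ (a'-\lambda b;b').$$
Operations of the first kind turn the right-hand entries of the last arc into $\sigma_j(Z)$. Operations of the second kind then remove the dependence of the $a_r$ on $Z$. Setting $Z=0$ in the potential now shows $\sum a_rb_r=0$. So the left-hand entries $c'_j$ of the last arc satisfy $\sum(c'_j-c_j(0,Z))\sigma_j(Z)=0$. The $\sigma_j(Z)$ form a regular sequence, so this is a combination of Koszul relations. Operations of the second kind among these rows therefore achieve $c'_j=c_j(0,Z)$.
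\end{proof}

Let $G$ be a colored $\Theta$-graph, and erase its $0$-colored edges. Remove a ball around the source, and join the sink to the new boundary by an arbitrary arc colored $N$. A \emph{diagram of $G$} is a diagram $D$ of the result, with the inputs at the bottom of the square and the output at the top.

By Lemma~\ref{lem:crossing}(b), $\hC(D)$ is homotopy equivalent to the complex $\Kos(0,0)$ with $N$ rows, whose differential is zero. Comparing with Lemma~\ref{lem:split}, we see that the total homology of $\overline C(D)$ is one-dimensional. Hence $D$ has a level. The same argument applies to a $k$-colored diagram $D_K$ of a knot cut open at a point.

Let $w_{ij}$ be the writhe in $D$ of the knot $e_i\cup\bar e_j$, and put
\begin{equation}\label{eq:phi}
\varphi(D)=\frac1N\sum_{i<j}k_ik_jw_{ij}.
\end{equation}
Up to a constant factor, this is the weighted writhe of \cite{BD26}. A positive crossing of $e_i$ with itself contributes $B(k_i)$, and a positive crossing of $e_i$ with a different edge $e_j$ contributes $-k_ik_j/N$.

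\begin{definition}
Set $\rho(G)=\ell(D)-\varphi(D)$ and $\Upsilon^N_G=\rho(G)/N$. For a knot we write $\rho_k(K)=N\Upsilon^N_K(2k/N)$.
\end{definition}

Modulo $\Z$, both $\ell(D)$ and $\varphi(D)$ are the sum of the shifts $\mp ab/N$ at the crossings. So $\rho(G)$ is an integer. By (M4) we have $\rho_0=\rho_N=0$, and we read the index of $\rho_k$ modulo $N$.

\begin{proposition}\label{prop:invariance}
The integer $\rho(G)$ depends only on the isotopy class of $G$. It is unchanged by merging parallel edges. For knots, $\rho_k(K)=\ell(D_K)-B(k)w(D_K)$, where $w$ is the writhe, and $\rho_k$ is additive under connected sum.
\end{proposition}

\begin{proof}
An isotopy carries neighborhoods of the vertices rigidly, up to braiding the edges there, and the $N$-colored arc is unique up to homotopy. So two diagrams of $G$ are related by the moves of Proposition~\ref{prop:moves} and by half twists of adjacent inputs. The former change $\ell$ and $\varphi$ equally.

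A positive crossing with colors $a,b$ has $C\geq-ab/N$. By Lemma~\ref{lem:support}(a), adding one at the inputs cannot decrease $\rho$. Further positive crossings complete it to a full twist of all the inputs. The full twist does not change $\rho$, because rotating the rest of the diagram undoes it while fixing the inputs. So the first crossing did not change $\rho$ either.

Given two parallel edges, draw them side by side and expand the sink so that they merge first. Slide the new vertex back to the inputs. With the inputs set to zero it becomes $\Kos(0,Y)$, which is an arc of the merged color. Neither $\ell$ nor $\varphi$ has changed.

Finally, by Lemma~\ref{lem:split}, inserting $D_K$ at a $k$-colored input tensors the filtered complex with $\Tot\overline C(D_K)$. This adds $\ell(D_K)$ to the level, and both statements about knots follow.
\end{proof}

The filtration of $\Tot\overline C(D_K)$ gives a spectral sequence. Its second page $H(H(\overline C,d_0),d_1)$ is the reduced $\Lambda^k$-colored $\slN$ homology of $K$. For $k=1$ this is the reduced homology of \cite{KR08}, since every resolution of $D_K$ is a sum of shifted arcs in $\hmf$. We normalize the gradings as Wu does, by a shift at each crossing which makes curls invisible.

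\begin{lemma}\label{lem:survivor}
The spectral sequence has a single surviving generator. It lies in homological degree $\rho_k(K)$ and $q$-degree $-(N+1)\rho_k(K)$.
\end{lemma}

\begin{proof}
Only the $q$-degree needs comment. By Lemma~\ref{lem:crossing}(b), the total degree of the generator is a sum of contributions from the crossings, each depending only on the sign. A single curl shows that these contributions are zero.
\end{proof}

\section{Saddles, cobordisms and foams}\label{sec:foams}

As in Ballinger's treatment of nonorientable bands for $N=2$ \cite{Bal20a}, the main estimate does not use the morphism induced by a saddle. Instead we compare the two sides of the saddle through a common quotient.

Call a polynomial $z$ in the marks of $D$ \emph{negligible} if it acts on $\hC(D)$ as $d\xi+\xi d$, where $\xi$ is linear over all the marks and lowers the filtration by at most $1$. If $X$ and $X'$ lie on the same edge or circle, then $\sigma_j(X)-\sigma_j(X')$ is negligible. Indeed, it is a sum of right-hand entries of arcs and of the differences in (R2), and we may add the corresponding homotopies. In particular, $\sigma_j(X)$ is negligible if the edge of $X$ starts at an input.

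Let $z=(z_1,\dots,z_s)$, with $z_j$ of $q$-degree $2j$. Let $\hC(D;z)=\hC(D)\otimes\Lambda[\eta_1,\dots,\eta_s]$ be the Koszul complex with $d\eta_j=z_j$. Here $\eta_j$ has filtration degree $0$ and total degree $2j-N-1$. The \emph{top part} of a finite-dimensional graded space is its nonzero summand of largest total degree.

\begin{lemma}\label{lem:koszul}
\leavevmode
\begin{enumerate}
\item[(a)] If each $z_j-z'_j$ is negligible, there is a graded isomorphism $\hC(D;z)\to\hC(D;z')$ which is the identity on $\hC(D)$ and lowers the filtration by at most $s$.
\item[(b)] If each $z_j$ is negligible and $2s\leq N$, then the inclusion $\hC(D)\to\hC(D;z)$ identifies the top parts of homology. The inverse identification lowers the filtration by at most $s$.
\item[(c)] Let $D$ and $D'$ differ by an oriented saddle between $s$-colored arcs with incoming marks $X_1,X_2$, and let $z_j=\sigma_j(X_1)-\sigma_j(X_2)$. Then $\hC(D;z)$ and $\hC(D';z)$ have isomorphic homology, as filtered and graded spaces.
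\end{enumerate}
\end{lemma}

\begin{proof}
(a) Change one entry at a time. If $z_j-z_j'=d\xi_j+\xi_jd$, use the map $x+\eta_jy\mapsto x+\xi_jy+\eta_jy$, where $x$ and $y$ do not involve $\eta_j$. It is a chain map because $\xi_j$ commutes with the other entries, and it lowers the filtration by at most $1$.

(b) Apply (a) with $z'=0$. The homology becomes $H(D)\otimes\Lambda[\eta_1,\dots,\eta_s]$, and every $\eta_j$ has negative degree. The inverse identification is the map in (a) followed by setting the $\eta_j$ to zero.

(c) We take each of $X_1,X_2$ to lie between two arcs. Then every term of $\hC(D)$ is free over $\Sym(X_1)\otimes\Sym(X_2)$, and $z$ is a regular sequence on it. So $\hC(D;z)\to\hC(D)/(z)$ is a quasi-isomorphism on every $F^h$, and likewise for $D'$. The two diagrams differ only in the factors
$$\Kos(X_1,Y_1)\otimes\Kos(X_2,Y_2)\qquad\text{and}\qquad\Kos(X_2,Y_1)\otimes\Kos(X_1,Y_2),$$
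and these are equal modulo $(z)$.
\end{proof}

For a band $b$ from a knot $K$ to a knot $K'$, our convention is that $e(b)$ is the framing of $K$ minus the framing of $K'$, where both framings are induced by one oriented surface containing $K\cup b$. In a diagram where $b$ is a small planar saddle, $e(b)=w(K)-w(K')$.

\begin{proof}[Proof of Theorem~\ref{thm:foam}]
The first sentence follows from the definition and Proposition~\ref{prop:invariance}. For the second, split off $s$-colored parallel copies of $e_2$ and $e_4$, lying in the square. They run in opposite directions there. An oriented saddle across the square turns them into parallel copies of $e_1$ and $e_3$, and merging these with $e_1$ and $e_3$ gives $G'$. So it suffices to compare diagrams $D,D'$ which differ by a planar saddle between two distinct edges colored $s$. Note that $2s\leq N$.

The $z_j$ of Lemma~\ref{lem:koszul}(c) are negligible in both diagrams. By parts (b) and (c), the top parts of $H(D)$ and $H(D')$ are identified by maps which, in either direction, lower the filtration by at most $s$. Hence $|\ell(D')-\ell(D)|\leq s$.

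The saddle turns some self-crossings of the two edges into crossings between them, and conversely. When a crossing of sign $\epsilon$ becomes a self-crossing, $\varphi$ increases by $\epsilon(B(s)+s^2/N)=\epsilon s$, and the writhe of the knot formed by the two edges increases by $2\epsilon$. All other contributions are unchanged. So $\varphi(D')-\varphi(D)=-\frac s2e(b)$, and
\begin{equation}\label{eq:square}
\big|\rho(G')-\rho(G)-\tfrac s2\,e(b)\big|\leq s .
\end{equation}
Dividing by $N$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
We work with $k$-colored diagrams of knots cut open at a point. Suppose first that $K_1$ is obtained from the split union of $K_0$ and an unlink by bands which merge the circles into $K_0$. Choose a diagram $D_1$ of $K_1$ in which the bands are planar saddles, and let $D$ be the result of undoing them. Reidemeister moves take $D$ to the disjoint union of a diagram of $K_0$ and crossingless circles. So $D$ has a level, and $\ell(D)-B(k)w(D)=\rho_k(K_0)$.

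The saddles give filtered maps $H(D)\to H(D_1)$ and $H(D_1)\to H(D)$. These commute up to sign with the equivalences of Lemma~\ref{lem:crossing}(b), which act on other tensor factors. By (W3), the first map is therefore surjective and the second injective. Both diagrams have levels, so $\ell(D)=\ell(D_1)$, and hence $\rho_k(K_0)=\rho_k(K_1)$. Every concordance is such a cobordism followed by the reverse of another. With Proposition~\ref{prop:invariance}, this shows that $\rho_k$ is a homomorphism on $\mathscr{C}$.

For the genus bound we may assume $2k\leq N$, since exchanging the two edges replaces $k$ by $N-k$ and reverses the knot. Up to concordances, a genus $g$ cobordism consists of $g$ pairs of saddles $D_0\to D_1\to D_2$. In each pair, the first saddle splits off a circle and the second, at a disjoint site, merges it back. Let $z$ and $z'$ be the sequences of Lemma~\ref{lem:koszul}(c) at the two sites, with $X_1$ on the circle of $D_1$ in both cases. Then $z$ is negligible in $D_0$, $z-z'$ is negligible in $D_1$, and $z'$ is negligible in $D_2$. Lemma~\ref{lem:koszul} identifies the top parts of the homologies of
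$$\hC(D_0),\quad\hC(D_0;z),\quad\hC(D_1;z),\quad\hC(D_1;z'),\quad\hC(D_2;z'),\quad\hC(D_2).$$
The third and fifth steps lower the filtration by at most $k$, and the others do not lower it. By symmetry, $|\ell(D_2)-\ell(D_0)|\leq2k$. The writhes are equal, so $|\rho_k(K)|\leq2k\,g_4(K)$.
\end{proof}

\section{Cables and Batson foams}\label{sec:cables}

Ballinger--Dunkerley simplify a torus knot through $\Theta$-graphs in the Heegaard torus, following a path in the Farey tree. We follow the same path on the boundary of a neighborhood of any knot $J$, and add up the errors in \eqref{eq:square}.

For coprime $p,q>0$, run the subtractive Euclidean algorithm from $(a_0,b_0)=(p,q)$ to $(a_r,b_r)=(1,1)$, and let $m_i=\min(a_i,b_i)$. Then $\sum_{i=0}^rm_i^2=pq$. Define
$$\psi(m,k)=m^2B(k)-B(mk),\qquad\Psi_{p,q}(k)=\sum_{i=0}^r\psi(m_i,k),\qquad E_{p,q}(k)=\sum_{i=0}^rB(m_ik),$$
so that $\Psi_{p,q}(k)=pqB(k)-E_{p,q}(k)$. The cable $J_{p,q}$ winds $p$ times along $J$.

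\begin{proposition}\label{prop:cable}
For every knot $J$ and every $k$,
$$-\Psi_{p,q}(k)-2E_{p,q}(k)\ \leq\ \rho_k(J_{p,q})-\rho_{pk}(J)\ \leq\ -\Psi_{p,q}(k).$$
\end{proposition}

\begin{proof}
We may assume $0<k<N$. Identify $T=\partial\nu(J)$ with $\mathbb{R}^2/\Z^2$, so that $(1,0)$ is the Seifert longitude and $(0,1)$ is the meridian. A curve of class $(a,b)$ has framing $Q(a,b)=ab$ in $T$. Put $x=\frac kN(p,q)$.

Take a lattice triangle or parallelogram which contains $x$ and has no lattice points except its vertices $v_i$. Suppose $x=\sum k_iv_i/N$, with integers $k_i\geq0$ summing to $N$. Joining an interior point to the $v_i$ and projecting to $T$ gives a $\Theta$-graph $G$ with colors $k_i$. Set
$$\lambda(G)=\rho(G)+\frac1N\sum_{i<j}k_ik_jQ(v_i-v_j)=\rho(G)+\sum_ik_iQ(v_i)-NQ(x).$$
For a parallelogram spanned by $u$ and $v$, the four edges bound a square in $T$, and opposite vertices give opposite sides of the square. Move color $s$ from each end of the diagonal $u+v$ to the other two vertices. This fixes $x$ and changes $\sum k_iQ(v_i)$ by $\frac s2(Q(u-v)-Q(u+v))=-\frac s2e(b)$. By \eqref{eq:square}, it changes $\lambda$ by at most $s$.

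The Euclidean algorithm produces bases $(u_i,v_i)$ of $\Z^2$ with $(p,q)=a_iu_i+b_iv_i$. It starts with the standard basis, and at each step replaces one vector by the sum of the two. Triangulate the plane by the lattice lines in the directions $u_i$, $v_i$ and $u_i+v_i$. Let $G_i$ be the graph of a triangle containing $x$. If $x$ lies on a side, the choice of triangle affects only a $0$-colored edge.

The graph $G_r$ is $J_{p,q}$, so
$$\lambda(G_r)=\rho_k(J_{p,q})+pqB(k).$$
In a cell of the lattice spanned by $u_i,v_i$, the point $x$ has coordinates $(\alpha,\beta)/N$, where $0\leq\alpha,\beta\leq N$ and $(\alpha,\beta)\equiv(ka_i,kb_i)$ modulo $N$. The colors of $G_i$ at the ends of the diagonal $u_i+v_i$ are $\min(\alpha,\beta)$ and $N-\max(\alpha,\beta)$. Their product divided by $N$ is
$$g_i=\tfrac12\big(B(ka_i)+B(kb_i)-B(ka_i-kb_i)\big)\geq0 .$$
In $G_0$, the pair of edges at the ends of the diagonal is the only pair with nonzero framing. Moreover, two edges of $G_0$ cobound a meridian disk, and merging them gives $J$ with color $pk$ modulo $N$. Hence
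$$\lambda(G_0)=\rho_{pk}(J)+g_0.$$

The triangulation for $G_{i-1}$ is obtained from that for $G_i$ by flipping the diagonals $u_i+v_i$. So $G_{i-1}$ is obtained from $G_i$ by moving the color
$$s_i=\min(\alpha,\beta,N-\alpha,N-\beta)=B(\alpha)+B(\beta)-\tfrac12B(\alpha+\beta)-\tfrac12B(\alpha-\beta).$$
To check the second equality, reduce by symmetry to $\beta\leq\alpha\leq N/2$, where both sides equal $\beta$. Since $(a_{i-1},b_{i-1})$ is $(a_i+b_i,b_i)$ or $(a_i,a_i+b_i)$, this can be rewritten as
$$s_i=B(m_{i-1}k)+g_i-g_{i-1}.$$
As $g_r=B(k)=B(m_rk)$, we get $\sum_{i=1}^rs_i=E_{p,q}(k)-g_0$. Therefore
$$\big|\rho_k(J_{p,q})+pqB(k)-\rho_{pk}(J)-g_0\big|\leq E_{p,q}(k)-g_0,$$
which implies both inequalities.
\end{proof}

\section{A twisting inequality for $\Upsilon^N$}\label{sec:twisting}

Consider a bundle of vertical strands with arbitrary orientations and with colors at most $N$. Let $m$ be the sum of the colors, with downward strands counted negatively. Let $\theta$ be the diagram in which the whole bundle follows a positive curl. This is a full twist together with a positive curl on each strand. Its inverse $\theta^{-1}$ follows a negative curl. By (M1), webs slide through $\theta^{\pm1}$ with no shift.

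Sliding webs through a twist in order to bound its support is an idea of Rozansky \cite{Roz14}; see also \cite{EH18}. Here it gives the exact bound we need.

\begin{proposition}\label{prop:twist}
We have $C(\theta)\geq B(m)$.
\end{proposition}

\begin{proof}
Suppose first that all strands point upward, with colors $k_1,\dots,k_n\in[0,N]$. We fix $n$ and $m$, and prove the two statements $C(\theta)\geq B(m)$ and $C(\theta^{-1})\leq-B(m)$ by descending induction on $\sum k_i^2$.

By (M1) and (M2), $C(\theta)$ is equivalent to the complex $P$ of the full twist braid, shifted by $\sum B(k_i)$. The top degree of $P$ is
$$\sum_iB(k_i)+2\sum_{i<j}\Big(\min(k_i,k_j)-\frac{k_ik_j}N\Big)\ \geq\ \sum_iB(k_i)\ \geq\ B(m).$$
Let $h<B(m)$. Then $P^h$ is a direct sum of webs $V$, in each of which some crossing with colors $a,b$ is replaced by a ladder $L_j$ with $j<\min(a,b)$. The horizontal slice through that ladder has colors $k'_i$ with $\sum k_i'=m$ and $\sum k_i'^2>\sum k_i^2$.

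If a color of $V$ exceeds $N$, then $V$ is zero. Otherwise we slide $\theta^{-1}$ to this slice and apply the inductive hypothesis. In either case $C(\theta^{-1})\,V\leq-B(m)$. Write $V_h$ for $V$ placed in degree $h$. Composition with $C(\theta^{-1})$ is an equivalence of the homotopy category of complexes over $\hmf$, so
\begin{equation}\label{eq:vanish}
\Hom(P,V_h)\cong\Hom\big(\mathrm{id},\,C(\theta^{-1})\,V_h\big)=0 .
\end{equation}
The last group vanishes because $C(\theta^{-1})\,V_h\leq h-B(m)<0$.

Suppose the identity of $P$ is homotopic to a chain map $f$ vanishing in degrees less than $h$. Then $f^hd_1=0$, so $f^h$ defines a chain map from $P$ to $P^h$ placed in degree $h$. By \eqref{eq:vanish}, $f^h=\chi d_1$ for some $\chi:P^{h+1}\to P^h$. The map $f-d_1\chi-\chi d_1$ vanishes in degree $h$ as well. Starting from the bottom of $P$, we conclude that $P\geq B(m)$. The argument for $\theta^{-1}$ is the same with arrows reversed. This completes the induction.

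Now allow downward strands. Insert the digon of (W2) into each of them, and slide one of its vertices through the curl. Inside the curl, a downward strand colored $k$ becomes an upward strand colored $N-k$ and a downward strand colored $N$. By (M1), (M2) and (M4), we can pull the $N$-colored strands out of the curl with no shift. What remains is the curl on a bundle of upward strands of total color congruent to $m$ modulo $N$, glued to diagrams which are concentrated in degree $0$. The first case now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Choose a diagram $D$ of $G$ such that inserting $\theta$ gives a diagram $D'$ of $G'$. Here $m=\sum a_ik_i$. Making the crossings of $\theta$ virtual recovers $D$. By Lemma~\ref{lem:support}(a) and Proposition~\ref{prop:twist}, $\ell(D')\geq\ell(D)+B(m)$. The writhe $w_{ij}$ increases by $(a_i-a_j)^2$, so \eqref{eq:phi} gives $\varphi(D')-\varphi(D)=\sum k_ia_i^2-m^2/N$. Thus
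\begin{equation}\label{eq:twist}
\rho(G')-\rho(G)\geq B(m)+\frac{m^2}N-\sum_ik_ia_i^2 .
\end{equation}
On the other hand,
$$N\sum_i\binom{a_i+j}2t_i=\sum_ik_ia_i^2+(2j-1)m+Nj(j-1).$$
This is smallest at $j=-\lfloor m/N\rfloor$, where the last two terms add up to $-B(m)-m^2/N$.
\end{proof}

For a knot and a disk meeting it algebraically $a$ times, \eqref{eq:twist} reads
\begin{equation}\label{eq:twistknot}
\rho_k(K')\geq\rho_k(K)-\psi(a,k).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Call a knot \emph{tight of weight $M$} if it is obtained from the unknot by positive full twists with intersection numbers $n_j$, such that $\sum n_j^2=M$ and $\rho_k=-\sum\psi(n_j,k)$ for all $k$. The unknot is tight of weight $0$. We claim that if $J$ is tight of weight $M$ and $q>pM$, then $J_{p,q}$ is tight of weight $pq$, and
\begin{equation}\label{eq:recursion}
\rho_k(J_{p,q})=\rho_{pk}(J)-\Psi_{p,q}(k).
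\end{equation}

The Euclidean algorithm builds $T(p,q-pM)$ from the unknot by positive full twists, whose intersection numbers are the $m_i$ of that pair. The twists which build $J$ then turn $T(p,q-pM)$ into $J_{p,q}$, now with intersection numbers $pn_j$. The sum of all the squares is $p(q-pM)+p^2M=pq$. Directly from the definitions,
$$\psi(pn,k)=\psi(n,pk)+n^2\psi(p,k),\qquad\Psi_{p,q}(k)=\Psi_{p,q-pM}(k)+M\psi(p,k).$$
So \eqref{eq:twistknot} gives
$$\rho_k(J_{p,q})\geq-\Psi_{p,q-pM}(k)-\sum_j\psi(pn_j,k)=\rho_{pk}(J)-\Psi_{p,q}(k).$$
Proposition~\ref{prop:cable} gives the opposite inequality, and the claim follows.

An algebraic knot is an iterated cable of the unknot with positive parameters satisfying $q_{i+1}>p_{i+1}p_iq_i$ \cite{EN85}. So \eqref{eq:recursion} applies at each stage. It remains to see that $N\Upsilon(2k/N)$ obeys the same recursion. By \cite{OSS17a},
$$\Upsilon_{T(m,m+1)}(t)=-i(i+1)-\tfrac12m(m-1-2i)t,\qquad i=\lfloor mt/2\rfloor,$$
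which at $t=2k/N$ equals $-\psi(m,k)/N$. Feller--Krcatovich \cite{FK17} show that $\Upsilon_{T(p,q)}=\sum_i\Upsilon_{T(m_i,m_i+1)}$. Tange \cite{Tan17} shows that
$$\Upsilon_{J_{p,q}}(t)=\Upsilon_J(pt\bmod2)+\Upsilon_{T(p,q)}(t)$$
when $J$ is an L-space knot and $q\geq2g(J)p$. Algebraic knots are L-space knots, and the genus formula for cables gives $2g(J)\leq M$ at each stage. So the recursions agree. Negative torus knots follow from Theorem~\ref{thm:hom}.
\end{proof}

\section{Comparison with knot Floer homology}\label{sec:compare}

We write $[K]$ for the class of $K$ modulo $\nu^+$-trivial knots. Let $P$ be the pretzel knot $P(5,-3,2)$, which Lewark \cite{Lew14} used to separate the $\slN$ slice-torus invariants from $\tau$. It is quasi-alternating \cite{CK09}, hence thin \cite{MO08}, and $\tau(P)=1$ \cite{Lew14}. By the description of thin complexes in \cite{Pet13}, $[P]=[T(2,3)]$.

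\begin{lemma}\label{lem:pretzel}
For $N\geq6$ we have $\rho_1(P)=0$.
\end{lemma}

\begin{proof}
The two crossings in the clasp of $P$ are negative. Changing one gives $T(2,5)\#T(2,-3)$, and resolving it gives the positive Hopf link. We apply the skein inequality of \cite[\S~2]{Lew14}, in the conventions used there, with $h$ as the homological variable. It bounds the Poincar\'e polynomial of the reduced HOMFLY-PT homology of $P$, coefficient by coefficient, by
\begin{multline*}
a^2(h^{-5}q^4+h^{-3}+h^{-1}q^{-4})+a^{-2}(h^{-1}q^4+2h+h^2+h^3q^{-4})\\
+h^{-4}q^6+3h^{-2}q^2+h^{-1}q^2+1+3q^{-2}+hq^{-2}+h^2q^{-6}.
\end{multline*}
By \cite{Ras15}, substituting $a=q^N$ bounds the reduced $\slN$ homology. These gradings agree with ours up to sign. By Lemma~\ref{lem:survivor}, the surviving generator contributes a monomial $h^iq^j$ with $|i|=|\rho_1(P)|$ and $|j|=(N+1)|i|$. For $N\geq6$, the only such monomial in the list is $1$.
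\end{proof}

To obtain a topologically slice example, we adapt a construction of Borodzik--Feller \cite{BF19}.

\begin{lemma}\label{lem:topslice}
There is a knot $J\in\mathscr{T}_0$ with $\rho_1(J)=2$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
For $0<m\leq N$ we have $\psi(m,1)=m(m-1)$. So $\rho_1=-2g$ on any fixed positive torus knot once $N$ is large. Every quasipositive surface is a subsurface of the fiber of such a knot \cite{Rud92}. By Theorem~\ref{thm:hom}, the same formula therefore holds for any fixed strongly quasipositive knot.

Let $\mathit{Wh}$ be the untwisted positive Whitehead double of $T(2,3)$. It is topologically slice and strongly quasipositive of genus one, and its maximal Thurston--Bennequin number is $1$. Present a genus $g$ Seifert surface of $P$ as a disk with $2g$ bands. Tie $n$ copies of $\mathit{Wh}$ into each band without changing its framing. The boundary $K_n$ of the new surface is topologically concordant to $P$.

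A crossing of two bands, of either sign, can be changed by a positive full twist along one of the two obvious disks. This disk meets the knot algebraically zero times. A sequence of such twists, independent of $n$, turns $K_n$ into a connected sum $K'_n$ of $g$ knots of genus one. Each summand bounds a plumbing of two annuli tied in $\#^n\mathit{Wh}$, with framings independent of $n$. Fix $n$ so large that these framings are below the maximal Thurston--Bennequin number of $\#^n\mathit{Wh}$. Then the annuli and their plumbings are quasipositive \cite{Rud95,Rud98}.

It follows that $\rho_1(K_n')=-2g$ for large $N$. A genus one knot with $\tau=1$ has class $[T(2,3)]$ by \cite[Theorem 1.2]{Sat19}, so also $\Upsilon_{K_n'}(1)=-g$. The twists do not decrease $\rho_1$, by \eqref{eq:twistknot}, and they do not decrease $\Upsilon$, by \cite[Theorem 1.1]{Zem19}. The genus bounds now force $\rho_1(K_n)=-2g$ and $\Upsilon_{K_n}(1)=-g=-g(K_n)$. By \cite[Theorem 1.6]{Sat19}, the last equality implies $[K_n]=g[T(2,3)]$.

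Take $J=P\#(-K_n)\#(g-1)\mathit{Wh}$. It is topologically slice, and $[J]=0$. For large $N$, Lemma~\ref{lem:pretzel} gives $\rho_1(J)=0+2g-2(g-1)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
The $(p,1)$-cable of a $\nu^+$-trivial knot is $\nu^+$-trivial \cite{KP18}, and that of a topologically slice knot is topologically slice. For fixed $p$ and $N$, Proposition~\ref{prop:cable} gives
\begin{equation}\label{eq:growth}
\rho_k\big((nJ)_{p,1}\big)=n\,\rho_{pk}(J)+O(1)\qquad\text{as }n\to\infty.
\end{equation}
For the first statement, take $J=P\#(-T(2,3))$ and $pk\equiv1$ modulo $N$. Then $[J]=0$ and $\rho_{pk}(J)=2$, so \eqref{eq:growth} is nonzero for large $n$.

For the second, take $J$ from Lemma~\ref{lem:topslice}. Consider a linear relation on $\mathscr{T}_0$ among the $\Upsilon^N(2/N)$, for finitely many large primes $N$. Given one of these primes, choose $p$ congruent to $1$ modulo it and divisible by the others. By \eqref{eq:growth}, the invariant for the chosen prime is unbounded on the knots $(nJ)_{p,1}$, while the others are bounded because $\rho_0=0$. So its coefficient vanishes.

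Finally, the integers $N\Upsilon^N(2/N)$ define a homomorphism $\mathscr{T}_0\to\prod_N\Z$ whose image has infinite rank. A countable subgroup of $\prod_N\Z$ is free \cite{Spe50}. So the image is isomorphic to $\Z^\infty$, and the surjection onto it splits.
\end{proof}

\end{document}
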